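\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Proof}{\par\medskip\underline{Proof} }
\begin{document}

\title{A REFLEXIVE BANACH SPACE ON WHICH EVERY OPERATOR IS SCALAR PLUS NUCLEAR}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a separable reflexive Banach space of infinite dimension, real or complex, on which each bounded operator is the sum of a multiple of the identity and a nuclear operator.
\end{abstract}

\section{Introduction}

An operator on a Banach space $X$ is {\em nuclear} if it is a sum $\sum y_k\otimes x_k$ with $x_k\in X$, $y_k\in X^*$ and $\sum\|x_k\|\|y_k\|<\infty$. The operators $\lambda\Id+N$, with $N$ nuclear, exist on every space. The question is whether there have to be others.

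Gowers and Maurey \cite{GM} built a space on which all operators are strictly singular perturbations of scalars. Ferenczi \cite{F} proved this for operators from any subspace of any complex hereditarily indecomposable space into the space. Argyros and Haydon \cite{AH} obtained a space where the perturbations are compact, and Wang and Zhu \cite{WZ} have recently given a reflexive one. These examples have bases, so they carry compact operators which are not nuclear.

In another direction, Pisier \cite{P1} built a space on which all norm limits of finite rank operators are nuclear. Aznay and Chabbabi \cite{AC} adapted his method to get a space which fails the approximation property and on which all compact operators are such limits. Their space contains $\ell_1$ and has non-compact strictly singular operators.

We show that the smallest possible algebra of operators occurs, and that it occurs on a reflexive space.

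\paragraph{Theorem}
{\em Over either scalar field, there is a separable reflexive Banach space $X$ of infinite dimension such that every operator on $X$ is $\lambda\Id+N$, with $\lambda$ a scalar and $N$ nuclear.}

\medskip
As in \cite{P1} and \cite{BP}, we attach finite dimensional $L_1$-spaces along Euclidean subspaces by maps of small norm. This idea, and the estimates which go with it, originate with Kisliakov \cite{K} and Pisier. To get reflexivity we arrange these spaces along a forest, with a weighted norm in the spirit of the James tree space \cite{Ja}. To remove operators we attach further spaces, built from Kashin splittings. The next section lists three conditions which imply the theorem.

\paragraph{Notation}
Scalars are real until the last section. The letter $H$ denotes finite dimensional Euclidean spaces, with norm $|\cdot|$, and $C$ denotes absolute constants which may change from line to line. We write $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm and $\pi_2$ for the $2$-summing norm. For $v:X\to H$, $\pi_2(v)$ is the supremum of $\|vu\|_{HS}$ over contractions $u:\ell_2^n\to X$, and $v$ extends to any space containing $X$ with norm at most $\pi_2(v)$. See \cite{DJT} for these facts and for cotype.

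A {\em cube} is a set $\Om=\{-1,1\}^n$, $n\ge0$, with its uniform probability. The coordinates $\om_i$ span $\Rad(\Om)\subset L_2(\Om)$. For a vector valued $f$ on $\Om$ we put $\hat f=(\E\,\om_if)_{i\le n}$. For a subspace $S\subset L_2(\Om)$, $\pr_S$ is the orthogonal projection, and $f\perp S$ means $\E\,sf=0$ for all $s\in S$. We call $S$ {\em $\kappa$-Euclidean} if $\|s\|_2\le\kappa\|s\|_1$ on $S$. By the Hahn--Banach theorem, each $s\in S$ is then $\pr_Sf$ for some $f$ with $\|f\|_\infty\le\kappa\|s\|_2$. By Khintchine's inequality, $\Rad(\Om)$ is $\sqrt3$-Euclidean.

We identify $\eta:\Om\to X^*$ with an operator $X\to L_2(\Om)$, and $\xi:\Om\to X$ with the operator $f\mapsto\E f\xi$ from $L_2(\Om)$ to $X$. Their operator norms are at most $\|\eta\|_\infty$ and $\|\xi\|_\infty$. For an operator $T$ on $X$,
\begin{equation}\label{trace}
|\tr(T\xi\eta)|=|\E\,\eta(\om)(T\xi(\om))|\le\|T\|\,\|\xi\|_\infty\|\eta\|_\infty .
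\end{equation}

\section{Lemma}

\paragraph{Lemma 1}
{\em Let $X$ be separable and reflexive. Suppose that the following hold, where $u:H\to X$, $v:X\to H$ and $T:X\to X$ are arbitrary.

(a) $X$ and $X^*$ have cotype $2$, and $\|vu\|_{HS}\le C\|u\|\|v\|$.

(b) There are weakly null sequences $(x_k)$ in $X$ and $(y_k)$ in $X^*$ such that $y_k(x_k)\to1$, and such that $\|\sum c_kx_k\|$ and $\|\sum c_ky_k\|$ are always at most $C\|c\|_{4/3}$.

(c) If $vu=0$, then $|\tr(vTu)|\le C\|T\|\|u\|\|v\|$.

Then every operator on $X$ is scalar plus nuclear.}

\Proof
Fix $T$. Passing to a subsequence, assume that $y_k(Tx_k)\to\lambda$. Let $\|u\|,\|v\|\le1$, and write $vu=\sum_{i\le n}\alpha_i\langle\cdot,b_i\rangle a_i$ with orthonormal bases $(a_i),(b_i)$ and $\alpha_i\ge0$. By (a), $\sum\alpha_i^2\le C$.

The distance from a weakly null sequence to a closed subspace of finite codimension tends to $0$. So we can choose successively large indices $k_1<\dots<k_n$, and $x_i',y_i'$ as close as we like to $x_{k_i},y_{k_i}$, with
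\[ vx_i'=vTx_i'=0,\quad y_i'u=y_i'Tu=0,\quad y_i'(x_j')=\delta_{ij},\quad y_i'(Tx_j')=0\ \ (i\ne j).\]
Put $u_1=\sum\sqrt{\alpha_i}\langle\cdot,b_i\rangle x_i'$ and $v_1=\sum\sqrt{\alpha_i}\,y_i'(\cdot)a_i$. By (b) and H\"older's inequality, $\|u_1\|,\|v_1\|\le C$. We have $(v-v_1)(u+u_1)=0$ and
\[ \tr\big((v-v_1)T(u+u_1)\big)=\tr(vTu)-\sum_i\alpha_i\,y_i'(Tx_i')\langle a_i,b_i\rangle .\]
The last sum is as close as we like to $\lambda\,\tr(vu)$. Hence, by (c),
\[|\tr(v(T-\lambda\Id)u)|\le C\|T\|.\]

Since $X$ and $X^*$ have cotype $2$, Pisier's factorization theorem \cite[Theorem 4.1]{P2} gives a constant $M$ such that every finite rank operator $F$ on $X$ is a product $uv$ with $\|u\|\|v\|\le M\|F\|$. So $F\mapsto\tr((T-\lambda\Id)F)$ is bounded for the operator norm. By the Hahn--Banach and Riesz theorems it equals $\int y(Fx)\,d\mu(x,y)$, for a finite signed measure $\mu$ on the weakly compact set $B_X\times B_{X^*}$. Taking $F$ of rank one gives $T-\lambda\Id=\int y\otimes x\,d\mu$. As $X$ and $X^*$ are separable, this is a Bochner integral in the space of nuclear operators.

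\paragraph{Consequence}
It suffices to find a separable reflexive space satisfying (a), (b) and (c). We first describe a class of spaces satisfying (a) and (b), and then choose in it a space satisfying (c).

\section{A norm on weighted forests}

\paragraph{Definition 1}
A {\em forest} is a set $\Gamma$ of nodes, divided into finite levels numbered $1,2,\dots$ Each node $t$ has a weight $\nu(t)>0$ and at most one parent, which lies on the preceding level. A {\em segment} $\sigma$ is a finite non-empty sequence of nodes, each the parent of the next. Its levels form an interval $I(\sigma)$.

For $f$ defined on $\Gamma$ with values in a normed space, put
\[ f(\sigma)=\sum_{t\in\sigma}f(t),\qquad f^\sharp(\sigma)=\max\{\|f(\tau)\|:\tau\mbox{ a subsegment of }\sigma\}.\]
This defines in particular $\nu(\sigma)$. For an interval $I\subset\N$, put
\[ w_f(I)=\sup\sum_i\frac{\|f(\sigma_i)\|^4}{\nu(\sigma_i)},\qquad [f]=w_f(\N)^{1/4}.\]
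The supremum is over finite families of segments such that the $I(\sigma_i)$ are disjoint subintervals of $I$. For a family $f=(f_\om)$ of such functions, $[f]_\infty=\max_\om[f_\om]$.

Let $W$ be the Banach space of real functions $\varphi$ on $\Gamma$ with $\|\varphi\|=[\varphi]<\infty$. Let $P_I$ be multiplication by the indicator of the levels in $I$.

\paragraph{Properties}
Call a function $w\ge0$ on intervals a {\em control} if $\sum w(I_k)\le w(I)$ whenever the $I_k$ are disjoint subintervals of $I$. Then $w_f$ is a control, and
\begin{equation}\label{control}
f^\sharp(\sigma)^4\le\nu(\sigma)\,w_f(I(\sigma)).
\end{equation}
Conversely, if $w$ is a control and $\|f(\sigma)\|^4\le\nu(\sigma)w(I(\sigma))$ for all $\sigma$, then $[f]^4\le w(\N)$.

For every partition of $\N$ into finitely many intervals $I_k$,
\begin{equation}\label{blocks}
\Big(\sum_k\|P_{I_k}\varphi\|^4\Big)^{1/4}\le\|\varphi\|\le\Big(\sum_k\|P_{I_k}\varphi\|^{4/3}\Big)^{3/4}.
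\end{equation}
The first inequality holds because $\|P_I\varphi\|^4=w_\varphi(I)$. For the second, cut $\sigma$ along the $I_k$ and use H\"older's inequality to get
\[ |\varphi(\sigma)|^4\le\nu(\sigma)\Big(\sum_kw_\varphi(I(\sigma)\cap I_k)^{1/3}\Big)^3 ;\]
then sum over a family of segments with Minkowski's inequality in $\ell_3$.

By (\ref{blocks}), the levels form a boundedly complete and shrinking finite dimensional decomposition of $W$. So $W$ is separable and reflexive. Its dual $Z$ also satisfies (\ref{blocks}). We write $d_t\in Z$ for evaluation at $t$, and $Z_I$ for the span of the $d_t$ with level in $I$. The finitely supported vectors are dense in $Z$, and $\|\sum_{t\in\sigma}d_t\|\le\nu(\sigma)^{1/4}$. The norm of $Z_{[1,m]}$ depends only on the first $m$ levels of $\Gamma$.

\section{Lemmas}

\paragraph{Lemma 2}
{\em There is an absolute constant $\kappa\ge5$ with the following property. If $V\subset L_2(\Om)$ is $5$-Euclidean and $\dim V\le|\Om|/2$, then $V^\perp$ is an orthogonal sum $K_1\oplus K_2$ such that $V+K_1$ and $V+K_2$ are $\kappa$-Euclidean.}

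\Proof
We use Szarek's volume ratio form of Kashin's theorem \cite[Chapter 6]{P3}. It says that if $q\le|\cdot|$ is a norm on a Euclidean space of dimension $d$, and its unit ball has at most $A^d$ times the volume of the Euclidean ball, then the space is an orthogonal sum of two subspaces on which $|\cdot|\le C(A)q$.

The unit ball of $L_1(\Om)$ contains that of $L_2(\Om)$ and has at most $2^{|\Om|}$ times its volume. So it is covered by $6^{|\Om|}$ translates of it. Projecting on $V^\perp$, we see that the theorem applies to $q(k)=\mathrm{dist}_{L_1}(k,V)$ with $A=36$. This gives $K_1$ and $K_2$. If $f=s+k$ with $s\in V$ and $k\in K_i$, then $\|k\|_2\le C\|f\|_1$ and $\|s\|_2\le5(\|f\|_1+\|k\|_2)$.

\medskip
We fix this $\kappa$. The next lemma is related to the work of Freeman and Gartland \cite{FG} on Lipschitz functions on quasiconformal trees. Its proof uses a variant of the play operator of hysteresis theory.

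\paragraph{Lemma 3}
{\em Let $\Lambda$ be a normed space and $q:\Lambda\to H$ a linear map. Let $\ell:H\to\Lambda$ be any map with $q\ell(h)=h$ and $\|\ell(h)\|\le|h|$. For every $H$-valued function $f$ on a finite forest, there is a $\Lambda$-valued function $F$ such that $qF=f$ and
\[\|F(\sigma)\|\le Cf^\sharp(\sigma)\quad\mbox{for all segments }\sigma.\]
Each $F(t)$ is a linear combination of vectors $\ell(h)$, with $h$ in the span of the values of $f$ at $t$ and its ancestors.}

\Proof
We define quantities which start from $0$ and are updated node by node along each branch. Let $g_0(t)$ be the sum of $f$ over $t$ and its ancestors. Let $R_j=33^{j-1}R_1$, where $R_1>0$ is smaller than every non-zero $|f(t)|$.

For $j\ge1$, a point $g_j$ follows $g_{j-1}$ in such a way that $e_j=g_{j-1}-g_j$ satisfies $|e_j|\le R_j$. When $g_{j-1}$ moves by $\delta$, let $z=e_j+\delta$, with $e_j$ the old value. Then $g_j$ moves by
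\[ \delta'=\begin{cases}0&\text{if }|z|\le R_j,\\
\delta&\text{if }|z|>R_j\text{ and }\langle\delta,z\rangle\ge|\delta||z|/2,\\
(|z|-R_j)z/|z|&\text{otherwise.}\end{cases}\]
In the third case $|\delta'|\le\langle\delta,z\rangle/|z|<|\delta|/2$. So in all cases
\begin{equation}\label{moves}
|\delta-\delta'|\le3(|\delta|-|\delta'|),\qquad\langle\delta',z\rangle\ge|\delta'|R_j/2 .
\end{equation}
Since $|g_{j-1}|\le\max|g_0|+R_j/32$, the point $g_j$ never moves when $j$ is large. Thus $g_0=\sum e_j$, a finite sum.

We lift $e_j$ to $G_j\in\Lambda$. When $e_j$ changes from $e$ to $e'$, put $\beta=\min(1,|e'-e|/R_j)$ and replace $G_j$ by
\[(1-\beta)G_j+\ell\big(e'-(1-\beta)e\big).\]
The argument of $\ell$ has norm at most $2\beta R_j$. By induction $qG_j=e_j$ and $\|G_j\|\le2R_j$, and $G_j$ moves by at most $4|e'-e|$. Let $F(t)$ be the increment of $\sum G_j$ at $t$. Only the estimate remains to be checked.

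Let $\rho=f^\sharp(\sigma)$. If $\rho=0$, nothing moves along $\sigma$. Otherwise let $j$ be the first index with $R_j\ge16\rho$, so that $R_j\le C\rho$. Along $\sigma$, the point $g_{j-1}$ stays within $\rho+2\sum_{i<j}R_i\le R_j/8$ of its position $c$ before $\sigma$. In particular its steps, and those of $g_j$, have length at most $R_j/4$. By the second part of (\ref{moves}), a step $\delta'$ of $g_j$ decreases $|c-g_j|^2$ by at least
\[ |\delta'|\,(R_j-R_j/4-R_j/4)=|\delta'|R_j/2 .\]
Initially $|c-g_j|\le R_j$. So $g_j$ travels a length at most $2R_j$ along $\sigma$. The first part of (\ref{moves}) telescopes, and shows that the $e_i$ with $i>j$ together travel at most $6R_j$. Hence $\|F(\sigma)\|\le4\sum_{i\le j}R_i+24R_j\le C\rho$.

\paragraph{Consequence}
Take for $\Lambda$ the space $L_\infty(\{-1,1\}^n)$ with its norm divided by $\sqrt3$, and $qF=\hat F$. Use (\ref{control}), and pass to a pointwise cluster point if $\Gamma$ is infinite. We find that for every $f:\Gamma\to\ell_2^n$ with $[f]<\infty$ there is
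\begin{equation}\label{lift}
\eta:\{-1,1\}^n\to W\quad\mbox{with}\quad\hat\eta=f,\quad\|\eta\|_\infty\le C[f].
\end{equation}

\paragraph{Lemma 4}
{\em There is an absolute constant $C_0\ge1$ such that, for every $u:H\to Z$ and all disjoint intervals $I_1,\dots,I_n$,}
\[\sum_k\|P_{I_k}u\|^4\le C_0^4\|u\|^4.\]

\Proof
Let $\alpha_k=\|P_{I_k}u\|=\varphi_k(uh_k)$, where $|h_k|\le1$, $\|\varphi_k\|\le1$ and $\varphi_k=P_{I_k}\varphi_k$. Put $f=(\alpha_k\varphi_k)_{k\le n}$. The $\varphi_k$ see disjoint parts of a segment $\sigma$, so by the Cauchy--Schwarz inequality
\[ |f(\sigma)|^4\le\nu(\sigma)\sum_k\alpha_k^4\,w_{\varphi_k}(I(\sigma)).\]
Thus $[f]\le\|\alpha\|_4$. With $\eta$ from (\ref{lift}),
\[ \sum_k\alpha_k^4=\E\,\eta(\om)\Big(u\sum_k\om_k\alpha_k^2h_k\Big)\le C\|u\|\,\|\alpha\|_4^3 ,\]
because $\E|\sum\om_k\alpha_k^2h_k|\le\|\alpha\|_4^2$.

\medskip
The following maximal inequality is due to M\'oricz \cite{M}.

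\paragraph{Lemma 5}
{\em Let $V_1,\dots,V_n$ be random vectors and $w$ a control. Suppose that $\E|\sum_{k\in I}V_k|^4\le w(I)^2$ for all intervals $I$. Then $\E\max_I|\sum_{k\in I}V_k|^4\le Cw([1,n])^2$.}

\Proof
Put $w_0=w([1,n])$ and $M=\max_j|\sum_{k\le j}V_k|$. It suffices to show by induction on $n$ that $\|M\|_4\le7\sqrt{w_0}$. Choose $h$ such that $w([1,h-1])$ and $w([h+1,n])$ are at most $w_0/2$, with $w(\emptyset)=0$. Let $M_1,M_2$ be the maxima for these two intervals. Then $M\le|\sum_{k\le h}V_k|+(M_1^4+M_2^4)^{1/4}$. So $\|M\|_4\le(1+7\cdot2^{-1/4})\sqrt{w_0}\le7\sqrt{w_0}$.

\paragraph{Definition 2}
Let $\Pi$ be a forest, with integers $n(\pi)$ which do not decrease from parent to child. Let $\widetilde\Pi$ be the forest of pairs $(\pi,\om)$ with $\om\in\{-1,1\}^{n(\pi)}$. The level and weight of $(\pi,\om)$ are those of $\pi$. Its parent is obtained by taking the parent of $\pi$ and truncating $\om$. For a real function $\varphi$ on $\widetilde\Pi$, put
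\[ J\varphi(\pi)=\widehat{\varphi(\pi,\cdot)}\in\ell_2^{n(\pi)}\subset\ell_2 .\]
A segment $\sigma$ of $\Pi$ and a long enough sequence of signs $\om$ determine a segment $\sigma_\om$ of $\widetilde\Pi$. By Bessel's inequality $|J\varphi(\sigma)|^2\le\E|\varphi(\sigma_\om)|^2$. In particular $[J\varphi]\le[\varphi]$.

\paragraph{Lemma 6}
{\em Let $\Om'$ be a cube and let $S'\subset L_2(\Om')$ be $\kappa$-Euclidean. Let $A=(A_{\om'})_{\om'\in\Om'}$ be a family of functions on $\Pi$, with $A_{\om'}(\pi)\in\ell_2^{n(\pi)}$, $[A]_\infty<\infty$ and $A\perp S'$. There is a family $a=(a_{\om'})$ of real functions on $\widetilde\Pi$ with
\[ Ja=A,\qquad a\perp S',\qquad[a]_\infty\le C[A]_\infty .\]
If $A$ vanishes on the first $m$ levels, so does $a$.}

\Proof
By compactness we may assume that $\Pi$ is finite. Let $[A]_\infty=1$. It is enough to find $a$ with the required properties, except that only $[Ja-A]_\infty\le1/2$, since we can then iterate on the error.

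Let $\epsilon>0$. For $h\in\ell_2^n$ there is a function $\ell(h)$ of $\om_1,\dots,\om_n$ with
\[\widehat{\ell(h)}=h,\qquad\|\ell(h)\|_\infty\le C_\epsilon|h|,\qquad\|\ell(h)-\langle h,\om\rangle\|_4\le\epsilon|h| .\]
Indeed, truncating $\langle h,\om\rangle$ at height $R|h|$ changes it by at most $C|h|/R$ in $L_4$, by Khintchine's inequality in $L_8$. The lost coefficients are restored by adding a function of sup norm at most $C|h|/R$. For each $h$ we use the smallest possible $n$.

Apply Lemma 3 to each $A_{\om'}$, with $qF=\hat F$ and the norm
\[\max\big(\|F\|_\infty/C_\epsilon,\ \|F-\langle\hat F,\om\rangle\|_4/\epsilon\big).\]
The function of $\om$ obtained at $\pi$ depends only on the first $n(\pi)$ signs. So we get real functions $M_{\om'}$ on $\widetilde\Pi$ with $JM=A$ and
\[ |M_{\om'}(\sigma_\om)|\le CC_\epsilon A_{\om'}^\sharp(\sigma),\qquad
\E_\om\big|M_{\om'}(\sigma_\om)-\langle A_{\om'}(\sigma),\om\rangle\big|^4\le C\epsilon^4A_{\om'}^\sharp(\sigma)^4 .\]

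Let $V=\pr_{S'}M$, an $S'$-valued function on $\widetilde\Pi$. Let $w$ be the control $\E_{\om'}w_{A_{\om'}}$, so that $w(\N)\le1$. Since $A\perp S'$, the two estimates and (\ref{control}) give
\[ V^\sharp(\sigma_\om)^4\le CC_\epsilon^4\,\nu(\sigma)w(I(\sigma)),\qquad
\E_\om|V(\sigma_\om)|^4\le C\epsilon^4\,\nu(\sigma)w(I(\sigma)).\]
On the subsegments of a given segment, $\sqrt{\nu w}$ is a control, by the Cauchy--Schwarz inequality. So by Lemma 5 the second estimate also holds for $V^\sharp$.

Now apply Lemma 3 on $\widetilde\Pi$ to $V$, with $\Lambda=L_\infty(\Om')$ normed by $\|\cdot\|_\infty/\kappa$ and $q=\pr_{S'}$. We get $D=(D_{\om'})$ with $\pr_{S'}D=V$ and $|D_{\om'}(\sigma_\om)|\le CV^\sharp(\sigma_\om)$. Put $a=M-D$. Then $a\perp S'$ and $[a]_\infty\le CC_\epsilon$. Moreover $A-Ja=JD$, and
\[ |JD_{\om'}(\sigma)|^4\le C\,\E_\om V^\sharp(\sigma_\om)^4\le C\epsilon^4\,\nu(\sigma)w(I(\sigma)).\]
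Here $C$ does not depend on $\epsilon$, so a small absolute $\epsilon$ gives $[JD]_\infty\le1/2$. The assertion about the first $m$ levels follows from the last sentence of Lemma 3.

\section{A class of quotient spaces}

Let $0<\theta\le1/(4C_0)$ be a small absolute constant, to be fixed in the proof of Proposition 1. Until then the constants $C$ do not depend on $\theta$.

\paragraph{Definition 3}
We build a forest $\Gamma$ level by level. The first level is one node of weight $1$. Suppose that $k$ levels have been built, and let $n_k=\dim Z_{[1,k]}$. Choose a finite $\theta^22^{-k}$-net ${\cal U}_k$, containing $0$, in the unit ball of the operators from $\ell_2^{n_k}$ to $Z_{\{k\}}$. These operators are extended by $0$ to the later coordinates of $\ell_2$.

A {\em path of length $k$} is a sequence $\pi=(u_j,\nu_j)_{j\le k}$, where $u_j\in{\cal U}_j$ and $\nu_j\in(0,1]$ is a multiple of $2^{-j}$, such that
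\begin{equation}\label{path}
\Big\|\sum_{j\in I}u_j\Big\|\le\theta\Big(\sum_{j\in I}\nu_j\Big)^{1/4}\quad\mbox{for every interval }I\subset[1,k].
\end{equation}
We give it level $k+1$, weight $\nu_k$ and $n(\pi)=n_k$. If $k>1$, its parent is obtained by deleting the last term. The paths form a forest $\Pi$. Level $k+1$ of $\Gamma$ contains level $k+1$ of $\widetilde\Pi$, with the same weights and parents.

Level $k+1$ may in addition carry one {\em frame} $\gamma=(\Om_\gamma,S_\gamma,r_\gamma)$. Here $\Om_\gamma$ is a cube, $S_\gamma\subset L_2(\Om_\gamma)$ and $S_\gamma^\perp$ are $\kappa$-Euclidean, and $r_\gamma:S_\gamma\to Z_{[1,k]}$ is an operator. The frame adds nodes $(\gamma,\om)$, $\om\in\Om_\gamma$, of weight $1$, without parent or children. For the $i$-th frame $\gamma_i$ we require
\begin{equation}\label{small}
\|r_{\gamma_i}\|\le\theta2^{-i}\Big/\max\big(1,\ \max_{j<i}|\Om_{\gamma_j}|^{1/2}\big).
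\end{equation}

\paragraph{Definition 4}
Let $\Pi^+$ be $\Pi$ together with the frames, regarded as isolated nodes of weight $1$. A {\em datum} is a function $A$ on $\Pi^+$ with $A(\pi)\in\ell_2^{n(\pi)}$, $A(\gamma)\in S_\gamma$ and $[A]<\infty$. For $\varphi\in W$ we define two data $J\varphi$ and $U\varphi$. On paths, $J\varphi$ is given by Definition 2. The other values are
\[ J\varphi(\gamma)=\pr_{S_\gamma}\varphi(\gamma,\cdot),\qquad U\varphi(\pi)=u_k^*\varphi,\qquad U\varphi(\gamma)=r_\gamma^*\varphi ,\]
where $u_k$ is the last operator of $\pi$.

We have $[J\varphi]\le\|\varphi\|$. If $\sigma$ is a segment of $\Pi$, then (\ref{path}) gives $|U\varphi(\sigma)|^4\le\theta^4\nu(\sigma)w_\varphi(I(\sigma)-1)$. With (\ref{small}), this yields $[U\varphi]\le2\theta\|\varphi\|$.

Put
\[Y=\{\varphi\in W:J\varphi=U\varphi\},\qquad X=Y^*.\]
We call such a space $X$ {\em admissible}. It is separable and reflexive, $X^*=Y$, and restriction is a quotient map $Q:Z\to X$.

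Let $Y_m$ be the space of $\varphi\in P_{[1,m]}W$ with $J\varphi=U\varphi$ on the first $m$ levels. Let $X_m=Y_m^*$, with quotient map $Q_m:Z_{[1,m]}\to X_m$. These depend only on the first $m$ levels. The value of $U\varphi$ on a level involves only lower levels of $\varphi$, so $P_{[1,m]}$ maps $Y$ into $Y_m$.

\paragraph{Lemma 7}
{\em Let $S'\subset L_2(\Om')$ be $\kappa$-Euclidean, and let $A=(A_{\om'})$ be a family of data with $A\perp S'$. There is $a:\Om'\to W$ with $Ja=A$, $a\perp S'$ and
\[\|a\|_\infty\le C[A]_\infty+C|\Om'|^{1/2}\sum_\gamma\max_{\om'}|A_{\om'}(\gamma)|,\]
provided that the sum is finite. If $S'=\Rad(\Om')$, the sum and the proviso can be omitted. If $A$ vanishes on the first $m$ levels, so does $a$.}

\Proof
On $\widetilde\Pi$ use Lemma 6. For a frame $\gamma$, choose $M$ on $\Om_\gamma\times\Om'$ with $\pr_{S_\gamma}M(\cdot,\om')=A_{\om'}(\gamma)$ and $|M(\om,\om')|\le\kappa|A_{\om'}(\gamma)|$. In the general case, define $a$ on the nodes of $\gamma$ by applying $\Id-\pr_{S'}$ to $M$ in the variable $\om'$. This multiplies the sup norm by at most $1+|\Om'|^{1/2}$.

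Now let $S'=\Rad(\Om')$, and put $\beta_\gamma=(\E|A_{\om'}(\gamma)|^4)^{1/4}$. The family $B_\om=\widehat{M(\om,\cdot)}$, indexed by $\Om_\gamma$, satisfies $|B_\om|\le\kappa\beta_\gamma$. It also satisfies $B\perp S_\gamma$, because $A\perp S'$. Apply Lemma 6 to $B$, on a forest with one node and with the roles of the two cubes exchanged. We get $M'$ with
\[|M'|\le C\beta_\gamma,\qquad \widehat{M'(\om,\cdot)}=B_\om,\qquad \pr_{S_\gamma}M'(\cdot,\om')=0.\]
Let $a=M-M'$ on the nodes of $\gamma$. The part of $a_{\om'}$ carried by frames has norm at most $C\big(\sum_\gamma(|A_{\om'}(\gamma)|^4+\beta_\gamma^4)\big)^{1/4}\le C[A]_\infty$.

\paragraph{Proposition 1}
{\em (i) If $A$ is a family of data with $A\perp\Rad(\Om')$, there is $a:\Om'\to W$ with $(J-U)a=A$, $\hat a=0$ and $\|a\|_\infty\le C[A]_\infty$.

(ii) Let $\gamma$ be a frame on level $m$, and let $b:\Om_\gamma\to Y_m$ satisfy $b\perp S_\gamma^\perp$. There is $a:\Om_\gamma\to Y$ with $P_{[1,m]}a=b$, $a\perp S_\gamma^\perp$ and $\|a\|_\infty\le2\|b\|_\infty$.

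(iii) Every $b\in Y_m$ is $P_{[1,m]}a$ for some $a\in Y$ with $\|a\|\le2\|b\|$.}

\Proof
For (i), solve $Ja_0=A$ and $Ja_{k+1}=Ua_k$ by Lemma 7. Then $\|a_{k+1}\|_\infty\le C\theta\|a_k\|_\infty$.

For (ii), let $a_0=b$. By Lemma 7 with $S'=S_\gamma^\perp$, choose $a_{k+1}\perp S_\gamma^\perp$ which vanishes on the first $m$ levels and satisfies $Ja_{k+1}=Ua_k$ on the others. Only frames later than $\gamma$ occur in this equation. So (\ref{small}) again gives $\|a_{k+1}\|_\infty\le C\theta\|a_k\|_\infty$. For (iii), do the same with $\Om'$ a point and $S'=0$.

We now fix $\theta$ so that $C\theta\le1/2$ in the three cases, and take $a=\sum a_k$.

\paragraph{Consequences}
By (iii), $\|Q_mz\|/2\le\|Qz\|\le\|Q_mz\|$ for $z\in Z_{[1,m]}$. We identify $X_m$, as a vector space, with $Q(Z_{[1,m]})$. Each level brings more nodes than scalar equations, so $\dim X_m\to\infty$ and $X$ has infinite dimension.

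\section{$X$ satisfies (a) and (b)}

In this section $X$ is any admissible space. A map with values in $Z$ is {\em finitely supported} if its range lies in some $Z_{[1,m]}$.

\paragraph{Proposition 2}
{\em Let $u:H\to Z$ be finitely supported. There are an orthonormal basis $(h_i)_{i\le n}$ of $H$ and a finitely supported $\xi:\{-1,1\}^n\to Z$ such that $Q\hat\xi_i=Quh_i$ and $\|\xi\|_\infty\le C\|u\|$.}

\Proof
Take $m$ with $u(H)\subset Z_{[1,m]}$ and $n_m\ge n$. The spaces $(\ker P_{[1,k]}u)^\perp$ increase and have dimension at most $n_k$. Choose a basis adapted to them, and identify $H$ with the first $n$ coordinates of $\ell_2^{n_m}$. Then $u$, extended by $0$, is {\em triangular}: for each $k$, $P_{\{k\}}u$ depends only on the first $n_k$ coordinates.

Consider any triangular $u:\ell_2^{n_m}\to Z_{[1,m]}$ with $\|u\|=\theta/(2C_0)$. Let $c_0=0$, and let $c_k$ be the maximum of $\sum\|P_{I_j}u\|^4$ over disjoint subintervals of $[1,k]$. Then $\|P_{[i,j]}u\|^4\le c_j-c_{i-1}$, and $c_m\le(\theta/2)^4$ by Lemma 4.

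Let $\nu_k$ be the smallest positive multiple of $2^{-k}$ which is at least $(2/\theta)^4(c_k-c_{k-1})$. Then $\nu_k\le1$ and $\sum\nu_k\le2$. Choose $u_k\in{\cal U}_k$ within $\theta^22^{-k}$ of $P_{\{k\}}u$. For $I=[i,j]$,
\[\Big\|\sum_{k\in I}u_k\Big\|\le\frac\theta2\Big(\sum_{k\in I}\nu_k\Big)^{1/4}+2\theta^22^{-i}\le\theta\Big(\sum_{k\in I}\nu_k\Big)^{1/4}.\]
So each $\pi_k=(u_j,\nu_j)_{j\le k}$ is a path. The function
\[\xi(\om)=\sum_{k\le m}d_{(\pi_k,(\om_1,\dots,\om_{n_k}))}\]
is a sum along a segment, so $\|\xi\|_\infty\le2^{1/4}$. By the equations defining $Y$, $Q\hat\xi_i$ is the image of the $i$-th unit vector under $Q\sum u_k$.

The error $u-\sum u_k$ is triangular, with norm at most $\theta^2\le\|u\|/2$. Rescale it and iterate; the resulting series converges in $Z_{[1,m+1]}$. Finally, average over the signs of index greater than $n$.

\paragraph{Proposition 3}
{\em For every $v:X\to\ell_2^n$ there is $\eta:\{-1,1\}^n\to X^*$ with $\hat\eta=v$ and $\|\eta\|_\infty\le C\|v\|$.}

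\Proof
Let $\|v\|=1$. By Proposition 2 and Bessel's inequality, $\|vQu\|_{HS}\le C\|u\|$ for finitely supported $u$.

Put $f(t)=vQd_t$. Given segments $\sigma_i$ on disjoint intervals, let $z_i=\nu(\sigma_i)^{-1/4}\sum_{t\in\sigma_i}d_t$ and $\alpha_i=|vQz_i|$. By (\ref{blocks}) in $Z$, the operator $h\mapsto\sum h_i\alpha_iz_i$ has norm at most $\|\alpha\|_4$. Hence $\sum\alpha_i^4\le C\|\alpha\|_4^2$. This means that $[f]\le C$.

By (\ref{lift}) there is a $W$-valued $\eta_0$ with $\hat\eta_0=f$ and $\|\eta_0\|_\infty\le C$. The coordinates of $f$ belong to $Y$, so $A=(U-J)\eta_0$ satisfies $\hat A=0$. Take $a$ from Proposition 1(i), and put $\eta=\eta_0+a$.

\paragraph{Consequences}
\

1. Proposition 3 and Bessel's inequality give $\|vu\|_{HS}\le C\|u\|\|v\|$ for all $u:H\to X$ and $v:X\to\ell_2^n$. Hence $\pi_2(v)\le C\|v\|$ and $\pi_2(u^*)\le C\|u\|$. In particular $u^*$ extends from $Y$ to $W$ with norm at most $C\|u\|$. We fix an absolute constant $C_1$ such that every $u:H\to X$ with $\|u\|\le5$ lifts through $Q$ with norm less than $C_1$.

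2. The space $X$ has cotype $2$. Given $x_1,\dots,x_n$, apply Proposition 3 to $v=(y_i)$, where $\|y_i\|=\|x_i\|$ and $y_i(x_i)=\|x_i\|^2$. This gives
\[\sum\|x_i\|^2=\E\,\eta(\om)\Big(\sum\om_ix_i\Big)\le C\Big(\sum\|x_i\|^2\Big)^{1/2}\E\Big\|\sum\om_ix_i\Big\|.\]

3. The space $Y$ has cotype $2$. Given $y_1,\dots,y_n$, choose finitely supported $z_i$ with $\|z_i\|\le2\|y_i\|$ and $y_i(z_i)=\|y_i\|^2$. The same argument, with Proposition 2, gives $(\sum\|y_i\|^2)^{1/2}\le C\,\E\|\sum\om_iy_i'\|$ for an orthogonal transform $(y_i')$ of $(y_i)$. Rademacher averages are dominated by Gaussian averages, which are invariant under this transform. So $Y$ has Gaussian cotype $2$, which is equivalent to cotype $2$ \cite[Chapter 12]{DJT}. This completes the proof of (a).

4. Let $(y_k)$ be normalized and weakly null in $Y$. Let $z_k\in Z$ be unit vectors with $y_k(z_k)=1$. We may assume that $z_k\to z$ weakly, and that $(y_k)$ and $(z_k-z)$ are summable perturbations of block sequences. By (\ref{blocks}), the sequences $x_k=Q(z_k-z)$ and $y_k$ satisfy (b).

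\section{A frame for a pair}

\paragraph{Definition 5}
A {\em pair of level $m_0$} consists of operators $u:\ell_2^n\to Z_{[1,m_0]}$ and $v:X_{m_0}\to\ell_2^n$, for some $n$, such that
\[\|u\|\le C_1,\qquad\|Q_{m_0}uh\|\ge|h|\ \mbox{ for all }h,\qquad\pi_2(v)\le1,\qquad vQ_{m_0}u=0 .\]

In Lemmas 8 and 9 we fix an admissible space $X$ and a pair, and put $E=Qu(\ell_2^n)$. An orthonormal basis of a space $H$ determines a cube $\Om$ and an isometry $L:H\to L_2(\Om)$ onto $\Rad(\Om)$. A function $f$ on a cube is {\em odd} if $f(-\om)=-f(\om)$.

\paragraph{Lemma 8}
{\em (i) Let $u':H\to Z$ be finitely supported. For some orthonormal basis of $H$, there are odd finitely supported $\xi,g:\Om\to Z$ with
\[Q\xi=Q(u'L^*+g),\qquad\hat g=0,\qquad\|g\|\le\|u'\|/20,\qquad\|\xi\|_\infty\le C\|u'\|.\]

(ii) Let $v':X\to H$ vanish on $E$. For every orthonormal basis of $H$, there are odd $\eta,g':\Om\to E^\perp\subset X^*$ with
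\[\eta=Lv'+g',\qquad\widehat{g'}=0,\qquad\|g'\|\le\|v'\|/20,\qquad\|\eta\|_\infty\le C\|v'\|.\]
Here $\|g\|$ and $\|g'\|$ are operator norms.}

\Proof
Write a vector valued function on a cube as $f=\sum f_d$, where $f_d$ is its Walsh component of degree $d$. For $0<\rho<1$, define its {\em smoothing} to be $\sum_{d\text{ odd}}\rho^{d-1}f_d$. The map $f\mapsto\sum\rho^df_d$ is convolution with a probability, so the smoothing has sup norm at most $\|f\|_\infty/\rho$. Its component of degree one is $f_1$. The rest has operator norm at most $\rho^2\|f\|_\infty$. Thus (i) follows from Proposition 2.

For (ii), it likewise suffices to find $\eta:\Om\to E^\perp$ with $\hat\eta=v'$ and $\|\eta\|_\infty\le C\|v'\|$. Smoothing the function given by Proposition 3, we get an $X^*$-valued $\eta_0=Lv'+g_0$ with $\|g_0\|\le C\rho^2\|v'\|$. Since $v'Qu=0$ and $\|Quh\|\ge|h|/2$, Consequence 1 of Section 6 gives
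\[\E\|\eta_0(\om)_{|E}\|^2\le4\|g_0Qu\|_{HS}^2\le C\rho^4\|v'\|^2 .\]
Let $\psi(\om)\in X^*$ be a norm preserving extension of $\eta_0(\om)_{|E}$. Then $\eta_0-\psi$ has values in $E^\perp$ and sup norm at most $C\|v'\|/\rho$. Its coefficients are $v'-\hat\psi$. The operator $\hat\psi$ vanishes on $E$, and $\|\hat\psi\|\le\|v'\|/2$ for a small absolute $\rho$. Now iterate on $\hat\psi$.

\medskip
Say that a real function $f$ on a cube $\Om$ {\em dominates} a number $t$ if $l=\pr_{\Rad(\Om)}f$ satisfies $\|l\|_2\ge t$ and $\|f-l\|_2\le\|l\|_2/10$.

\paragraph{Lemma 9}
{\em (i) Let $u':H\to Z$ be finitely supported, and let $\delta>0$. On some cube there are odd finitely supported $Z$-valued functions $\xi,g$, with $\|\xi\|_\infty\le C\|u'\|$ and $\|g\|\le\delta$, such that $(\xi-g)^*y$ dominates $|u'^*y|$ for every $y\in Y$.

(ii) Let $v':X\to H$ vanish on $E$, and let $m\ge m_0$. On some cube there is an odd $Y_m$-valued function $\eta$, whose values vanish on $E$, such that $\|\eta\|_\infty\le C\|v'\|$ and $\eta x$ dominates $|v'x|$ for every $x\in X_m$.}

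\Proof
(i) Let $u_0=u'$. Apply Lemma 8(i) to $u_k$ to get $\xi_k,g_k,L_k$, and put $u_{k+1}=10g_k$. Then $\|u_k\|\le2^{-k}\|u'\|$. On the product of the cubes of index $k\le N$, put $\xi=\sum_{k\le N}\xi_k$ and $g=g_N$, with $N$ so large that $\|g\|\le\delta$. For $y\in Y$,
\[(\xi-g)^*y=\sum_{k\le N}L_ku_k^*y+\sum_{k<N}g_k^*y .\]
All the terms are orthogonal, the first sum is the component of degree one, and $\|g_k^*y\|_2=|u_{k+1}^*y|/10$. This proves (i).

(ii) Do the same with Lemma 8(ii), $v_0=v'$ and $v_{k+1}=10g_k'$. Restrict everything to $X_m$, and put $\eta=\sum_{k<N}\eta_k+L_Nv_N$, where $L_N$ comes from a basis of $v_N(X_m)$. The last term has sup norm at most $2^{-N}(\dim X_m)^{1/2}\|v'\|$, which is at most $\|v'\|$ for large $N$. The domination follows as in (i).

\paragraph{Proposition 4}
{\em Let $X^\circ$ be admissible with finitely many frames. Let $(u,v)$ be a pair of level $m_0$ in $X^\circ$, and let $\delta>0$. For every large $m$, one can add on level $m$ a frame $\gamma$ with $\|r_\gamma\|\le\delta$ and the following property.

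Let $X$ be any admissible space whose first $m$ levels are those of $X^\circ$ with $\gamma$ added. Then $v$ has an extension $\tilde v:X\to\ell_2^n$ with $\|\tilde v\|\le C$ and
\[|\tr(\tilde vTQu)|\le C\|T\|\quad\mbox{for every operator $T$ on $X$.}\]}

\Proof
The first three steps take place in $X^\circ$.

\medskip
{\em Step 1.} Since $\pi_2(v)\le1$, $v$ extends to an operator $v_0$ on $X^\circ$ with $\|v_0\|\le2$. It vanishes on $E$. Put $u_0=u$. Given $u_k$ and $v_k$, apply the two parts of Lemma 8 with the same basis, and put $u_{k+1}=-g_k$, $v_{k+1}=g_k'$. Since $g_kL=0$ and $L^*g_k'=0$,
\[Qu_kv_k=Q\xi_k\eta_k+Qu_{k+1}v_{k+1}.\]
Choose $N$ with $\|u_N\|\le\delta/2$. On the product $\Om_0$ of the cubes of index $k<N$, put $\xi^0=\sum_{k<N}\xi_k$ and $\eta^0=\sum_{k<N}\eta_k$. Their sup norms are at most $C$. The terms have mean zero and depend on separate variables, so
\[Quv_0=Q\xi^0\eta^0+Qu_Nv_N .\]

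{\em Step 2.} Apply Lemma 9(i) to the operator $10\xi^0$. We get $\xi^1$ and $g$ on a cube $\Om_1$, with $\|g\|\le\delta/2$. Let $m>m_0$ be beyond all frames of $X^\circ$, and so large that $\xi^0,\xi^1,g,u_N$ have values in $Z_{[1,m-1]}$. Apply Lemma 9(ii) to the operator $x\mapsto(10\eta^0x,v_Nx)$, with values in an orthogonal sum. We get $\eta^1$ on a cube $\Om_2$. On $\Om=\Om_0\times\Om_1\times\Om_2\times\{-1,1\}$, put
\[\xi=\xi^0+\xi^1,\qquad\eta=\eta^0_{|X_m^\circ}+\eta^1,\qquad V=\eta(X_m^\circ)+(\xi-g)^*(Y^\circ).\]
Then $\|\xi\|_\infty,\|\eta\|_\infty\le C$, the values of $\eta$ vanish on $E$, and $\dim V\le|\Om|/2$.

Let $f=\eta x+(\xi-g)^*y\in V$. Let $l_1$ and $l_2$ be the components of degree one of $(\xi^1-g)^*y$ and $\eta^1x$. They are orthogonal. With $l=l_1+l_2$, domination gives
\[\|f-l\|_2\le(\|l_1\|_2+\|l_2\|_2)/5\le0.3\,\|l\|_2 .\]
Since $\|l\|_1\ge\|l\|_2/\sqrt3$, the space $V$ is $5$-Euclidean. Note also that
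\[|v_Nx|\le\|l_2\|_2\le\|\eta x\|_2 .\]

{\em Step 3.} Take $K_1,K_2$ from Lemma 2, and let $S=\eta(X_m^\circ)\oplus K_1$. As $S\subset V+K_1$ and $S^\perp\subset V+K_2$, both are $\kappa$-Euclidean. For $x\in X_m^\circ$ and $k\in K_1$, put
\[r(\eta x+k)=u_Nv_Nx-g(\eta x+k).\]
By the last inequality of Step 2, this defines $r:S\to Z_{[1,m-1]}$ with $\|r\|\le\delta$. Our frame is $\gamma=(\Om,S,r)$.

The operator $Q(\xi-g)$ vanishes on $V^\perp$, which contains $K_1$. Since odd functions of separate variables are orthogonal, $(\xi-g)\eta x=\xi^0\eta^0x$. So by Step 1,
\begin{equation}\label{key}
Q(\xi+r)(\eta x+k)=Qu(v_0x).
\end{equation}
Both sides are images of vectors of $Z_{[1,m-1]}$. So (\ref{key}) is an identity in $X^\circ_{m-1}=X_{m-1}$, and it remains true in $X$.

\medskip
{\em Step 4.} We now work in $X$. For $\om\in\Om$, let $b(\om)$ agree with $\eta(\om)$ on the old nodes of the first $m$ levels, and put
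\[b(\om)(\gamma,\om')=-\eta(\om)(\xi(\om')).\]
Then $\|b\|_\infty\le C$. The equation $Jb(\om)(\gamma)=Ub(\om)(\gamma)$ says that $\eta(\om)((\xi+r)s)=0$ for all $s\in S$. This holds by (\ref{key}), because $\eta(\om)$ vanishes on $E$. Thus $b(\om)\in Y_m$.

Each coordinate of $b$, as a function of $\om$, belongs to $\eta(X_m^\circ)\subset S$. So Proposition 1(ii) extends $b$ to $a:\Om\to X^*$, with $\|a\|_\infty\le C$ and $a(X)\subset S$.

Put $\zeta(\om)=Q(\xi(\om)+d_{(\gamma,\om)})$, so that $\|\zeta\|_\infty\le C$. By the equation of the frame, $\zeta s=Q(\xi+r)s$ for $s\in S$. By (\ref{key}), the operator $\zeta a$ therefore has its range in $Qu(\ell_2^n)$. Write $\zeta a=Qu\tilde v$; then $\|\tilde v\|\le2\|\zeta a\|\le C$. For $x\in X_{m_0}$ we have $ax=\eta x$, so $\tilde vx=vx$ by (\ref{key}). Finally $\tr(\tilde vTQu)=\tr(T\zeta a)$, and (\ref{trace}) applies.

\section{Conclusion}

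We choose the frames one at a time. Start from an admissible space without frames, and declare its first level to be final. Whenever a level $m$ becomes final, choose for each $n$ a countable dense set of pairs of level $m$, and add these pairs to a list.

At each step take a pair from the list. Add the frame given by Proposition 4, on a level $m$ beyond the final ones, with $\delta$ small enough for (\ref{small}). Declare the first $m$ levels to be final, and rebuild the later ones without frames. With a diagonal enumeration, every listed pair is treated at some step.

The final levels define an admissible space $X$, in which the conclusion of Proposition 4 holds for every listed pair. By Section 6, $X$ satisfies (a) and (b). We check (c).

Let $u:\ell_2^n\to X$ and $v:X\to\ell_2^n$ satisfy $vu=0$. Since $\pi_2(v)\le C\|v\|$, we may assume that $\|u\|\le1$ and $\pi_2(v)\le1$. By Dvoretzky's theorem there is $u':\ell_2^n\to\ker v$ with $3|h|\le\|u'h\|\le4|h|$. Writing $u=(u+u')-u'$, we reduce to the case $2|h|\le\|uh\|\le5|h|$.

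Lift $u$ to $Z$ with norm less than $C_1$. The lifting has values in $\ker vQ$. This subspace is closed and of finite codimension, so its finitely supported vectors are dense in it. By approximation, we may assume that $u=Q\bar u$, where $\bar u$ is finitely supported, $\|\bar u\|\le C_1$ and $\|Q\bar uh\|\ge|h|$.

For every large $m$, $(\bar u,v_{|X_m})$ is a pair of level $m$. Choose a listed pair $(u_m,v_m)$ of level $m$ within $1/m$ of it. The extensions $\tilde v_m$ are uniformly bounded and converge to $v$ on $\bigcup X_k$, hence pointwise on $X$. Therefore, for every operator $T$ on $X$,
\[|\tr(vTu)|=\lim_m|\tr(\tilde v_mTQu_m)|\le C\|T\| .\]
This is (c), and Lemma 1 gives the theorem for real scalars.

The complexification of $X$ is separable and reflexive. Every complex linear operator on it is $T_1+iT_2$, with $T_1$ and $T_2$ operators on $X$. So it is again scalar plus nuclear, and the theorem is proved.

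\paragraph{Remark}
Two natural strengthenings are impossible.

First, reflexivity cannot be replaced by uniform convexity, since every super-reflexive space of infinite dimension carries a compact non-nuclear operator \cite{DJ}.

Second, no space has the nuclear analogue of the property of all subspaces studied in \cite{F} and \cite{WZ}. Take a subspace with a basis, and let $P_n$ be the projections onto successive blocks of $n^6$ basis vectors. The operator $\sum n^{-2}P_n$ into the whole space is compact. It is not nuclear, since its restriction to the $n$-th block has $2$-summing norm $n$.

\end{document}
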